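\documentclass{article}
\usepackage{amsmath,amssymb}
\newcommand{\PP}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\dv}{\operatorname{div}}
\newtheorem{teo}{Theorem}[section]
\newtheorem{df}[teo]{Definition}
\newtheorem{lem}[teo]{Lemma}
\newtheorem{cor}[teo]{Corollary}
\newtheorem{oss}[teo]{Remark}
\newtheorem{prop}[teo]{Proposition}
\newenvironment{proof}{\medskip\noindent{\bf Proof.}}{\hfill\rule{.5em}{1em}\medskip}

\begin{document}

\title{Canonical symplectic structures of 4-manifolds and diffeomorphism type.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A symplectic form is called canonical if it represents its own canonical
class. We show that a simply connected smooth 4-manifold does not determine
its canonical symplectic structure. The number of inequivalent ones can be
exponential in the second Betti number, even when their classes are permuted
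by homeomorphisms, and this order of growth is optimal for the number of
classes.

Every finitely presented group is moreover the fundamental group of a
4-manifold with arbitrarily many inequivalent canonical forms. The proofs rest
on a surgery along Lagrangian surfaces of higher genus, which can be performed
with either sign.
\end{abstract}

\section{Introduction}

This note concerns the uniqueness problem for symplectic forms on a closed
4-manifold whose cohomology class is a nonzero multiple of the first Chern
class. When the multiple is positive the answer is known: the manifold is a
del Pezzo surface, and the form is unique up to diffeomorphism and scaling
(cf. the survey \cite{sal}). We deal with the negative case.

Unless otherwise stated, 4-manifolds are closed, connected and oriented, and
symplectic forms induce the given orientation. We write
$K(\omega)=-c_1(\omega)$, and use the same letter for an oriented surface and
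for its Poincar\'e dual.

\begin{df}
A symplectic form $\omega$ on $X$ is canonical if $[\omega]=K(\omega)$ in
$H^2(X,\R)$. Two symplectic forms are equivalent if one of them can be joined,
through symplectic forms, to a pull back of the other by a diffeomorphism. The
divisibility $\dv(\omega)$ is the nonnegative generator of the group of values
of $K(\omega)$ on $H_2(X,\Z)$. It is an invariant of equivalence.
\end{df}

Catanese (\cite{cat2}) showed that every minimal surface of general type has a
distinguished canonical form. It is not known whether diffeomorphic surfaces
are always symplectomorphic for these forms. The evidence so far points to
uniqueness: for $p_g>0$ the class $\pm K$ is a differentiable invariant
(\cite{wit}), and the Horikawa surfaces, long the main test case, were recently
shown to be canonically symplectomorphic (\cite{aak}). In real dimension six,
instead, uniqueness fails for a soft reason. One multiplies by a suitable
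curve, in the manner of Ruan (\cite{ruan}), the homeomorphic surfaces with
different divisibilities of \cite{cat1}.

Simply connected 4-manifolds with inequivalent symplectic forms were found by
McMullen and Taubes (\cite{mt}), and then by Smith (\cite{smi}), Vidussi
(\cite{vid}) and Hamilton (\cite{ham}). In these constructions the canonical
classes differ by combinations of disjoint tori of square zero, and we shall
see in Section 2 that this prevents the forms from being canonical. The
examples of LeBrun (\cite{leb}), Kodaira fibrations with the reversed
orientation, do not come from tori and are closer in spirit to ours. They are
however aspherical, and the forms considered there are Thurston's.

We show that uniqueness fails in dimension four, already in the simply
connected case.

\begin{teo}\label{main}
There is a constant $c$ such that for each $k\geq1$ there exists a simply
connected 4-manifold $X$, with $b^+(X)>1$ and $b_2(X)\leq ck$, carrying
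$2^{k-1}$ canonical symplectic forms with the following properties:

a) none of them is equivalent to another one, or to the opposite of another
one;

b) their canonical classes are primitive, and each is carried to each other
one by an orientation preserving homeomorphism of $X$.
\end{teo}

For arbitrary symplectic forms, the homotopy type does not bound the number of
inequivalent canonical classes (\cite{vid}). For canonical forms it does, and
Theorem \ref{main} gives the correct order of growth.

\begin{teo}\label{growth}
Let $N(b)$ be the largest number of orbits of orientation preserving
diffeomorphisms on the set of classes of canonical forms, among simply
connected 4-manifolds with $b^+>1$ and $b_2\leq b$. Then, for $b\geq c$,
$$2^{\,b/c-2}\leq N(b)\leq 2^{\,6b+4}.$$
\end{teo}

There is also no restriction coming from the fundamental group. The next
result needs no gauge theory.

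\begin{teo}\label{group}
Let $M$ be a symplectic 4-manifold and $n$ an odd positive integer. Then there
are a 4-manifold $X$, a map $X\to M$ of degree one inducing an isomorphism of
fundamental groups, and for each positive divisor $m$ of $n$ a canonical form
$\omega_m$ on $X$ with $\gcd(n,\dv(\omega_m))=m$.
\end{teo}

All the examples come from one operation. Let $L$ be a surface with $L^2=e>0$.
We replace its tubular neighbourhood, a bundle of discs over $L$, by a
fibration in punctured tori over $L$. This fibration is the complement of a
section of square $-e$ in an elliptic fibration, and over a disc it is the
Milnor fibre
$$y^2=x^3+t^{6e}-1 .$$
The fundamental group does not change, and for $L$ symplectic the canonical
class changes by $2L$. If $L$ is Lagrangian, it can be made symplectic with
either orientation, while the resulting smooth manifold stays the same.

\begin{teo}\label{signs}
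Let $\omega$ be a canonical form on $Y$, and let $L_1,\dots,L_r$ be disjoint
connected oriented Lagrangian surfaces of genus at least $2$. Then there are a
4-manifold $X$, a map $\pi:X\to Y$ of degree one inducing an isomorphism of
fundamental groups, and for each $\epsilon\in\{\pm1\}^r$ a canonical form
$\Omega_\epsilon$ on $X$ with
$$[\Omega_\epsilon]=\pi^*\Big(K(\omega)+2\sum_i\epsilon_iL_i\Big).$$
\end{teo}

The perturbation of Lagrangian surfaces to symplectic ones is due to Gompf
(\cite{gom}), and the idea of exploiting the choice of signs is Smith's
(\cite{smi}), in the case of tori. Our manifolds have a disconnected canonical
surface with components of higher genus, a phenomenon studied by Fintushel and
Stern (\cite{fs}).

\section{A digression on basic classes, and a problem.}

We use the following two results on Seiberg--Witten basic classes, valid for
$b^+(X)>1$.

\medskip
{\bf (T)} (Taubes, \cite{t1,t2}) If $\omega$ is symplectic, then $K(\omega)$
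is a basic class. Every basic class $K'$ satisfies
$|K'\cdot[\omega]|\leq K(\omega)\cdot[\omega]$, with equality only for
$K'=\pm K(\omega)$.

\medskip
{\bf (A)} (\cite{km,mst}) If $R$ is a connected embedded surface of genus
$g\geq1$ with $R^2\geq0$, every basic class satisfies
$|K'\cdot R|\leq 2g-2-R^2$. In particular basic classes vanish on embedded
tori of square zero.

\begin{prop}\label{upper}
Assume $b^+(X)>1$, and let $\omega$ be a canonical form with class $K$.

i) If $K'\neq K$ is the real canonical class of another symplectic form, then
$(K-K')^2>0$.

ii) At most $2^{\,6b_2+4}$ classes in $H^2(X,\R)$ contain a canonical form.
\end{prop}

\begin{proof}
All canonical classes have the same square $q=2\chi+3\sigma$, where $\chi$ is
the Euler number and $\sigma$ the signature, and $q=[\omega]^2>0$. By (T) we
have $-q\leq K\cdot K'<q$, whence i).

For ii) we use the polynomial method familiar from spherical codes
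(cf. \cite{dgs}). Since $K$ is characteristic, $K\cdot K'\equiv q$ modulo $2$.
Hence the polynomial
$$f_K(x)=\prod_{j=1}^q(K\cdot x-q+2j)$$
on $H^2(X,\R)$ is nonzero at $K$ and vanishes at the class of every other
canonical form. These polynomials are therefore linearly independent, and
their number is at most $\binom{b_2+q}{q}\leq 2^{b_2+q}$. Finally,
$q=4-4b_1+5b^+-b^-\leq 5b_2+4$.
\end{proof}

\begin{oss}
By i), if two distinct real canonical classes differ by a combination of
disjoint tori of square zero, neither of them is the class of a canonical
form.
\end{oss}

Our forms are distinguished by the position of their classes in $H^2(X,\Z)$.
Two problems thus remain open. The first is whether {\em cohomologous}
symplectic forms on a closed 4-manifold are always symplectomorphic
(cf. \cite{sal}, and \cite{iida} for a Stein analogue). The second is the
question on complex surfaces recalled in the introduction. Our results do not
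decide either of them.

\section{Proofs of the Theorems}

We begin by recalling the symplectic sum (\cite{gom}, Theorem 1.4).

\begin{teo}[Gompf]\label{sum}
Let $L\subset(Y,\omega)$ and $C\subset(Z,\theta)$ be connected symplectic
surfaces with $L^2=-C^2$. Let $f:L\to C$ be a symplectomorphism, covered by an
isomorphism $\psi$ of normal bundles which reverses the orientation of the
fibres. Let $Y^\circ$, $Z^\circ$ be the complements of given open tubular
neighbourhoods, and let $X$ be obtained by joining their boundaries by a
collar, according to $\psi$. Then $X$ has a symplectic form equal to $\omega$
on $Y^\circ$ and to $\theta$ on $Z^\circ$.
\end{teo}

By a {\em block of genus $g$} in a symplectic 4-manifold we mean an embedded
product $\Sigma\times T$ on which the symplectic form is a sum of area forms.
Here $\Sigma$ and $T$ are compact surfaces with one boundary component, of
respective genera $g$ and $1$.

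\begin{lem}\label{model}
Let $g,e\geq1$ and $0<A<2g-2+e$. There is a symplectic 4-manifold $(Z,\theta)$
with a map $p:Z\to C$ onto a closed surface of genus $g$, and with a section,
also denoted by $C$, such that the following hold, $F$ being the fibre class.

i) The section is symplectic, of area $A$ and square $-e$.

ii) $K(\theta)=(2g-2+e)F$, and $[\theta]-K(\theta)$ is a real multiple of $C$.
Moreover $\chi(Z)=12e$ and $\sigma(Z)=-8e$.

iii) The map $p$ induces an isomorphism $\pi_1(Z-C)\to\pi_1(C)$.

iv) $Z-C$ contains a connected symplectic surface $R$ of class $2C+2eF$, and a
block of genus $g$ disjoint from $R$.

v) The complement of $C$ and of the block contains $2e-2$ disjoint embedded
tori of square zero, and $2e-2$ two-dimensional cycles whose intersection
matrix with these tori is nonsingular.
\end{lem}

\begin{proof}
Let $q:E\to\PP^1$ be the Weierstrass fibration $y^2=x^3+t^{6e}-1$. It is a
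smooth surface with $6e$ cuspidal fibres. All the other fibres, including
$F_\infty$, are smooth. The zero section $C_E$ has square $-e$, and
$K_E=(e-2)F$. The curve $R_E=\{x=0\}$ is a smooth connected bisection of class
$2C_E+2eF$, disjoint from $C_E$ and transverse to $F_\infty$.

All fibres being irreducible, Nakai's criterion and the convexity of the
K\"ahler cone show that $\beta F+\tau C_E$ is a K\"ahler class for
$\beta>\tau e>0$. Let $\theta_E$ be a K\"ahler form in this class, where
$$\tau e=2g-2+e-A,\qquad \beta=\tau e+A/2 .$$

Choose an open disc $\Delta\subset C$ and a smooth map $\varphi:C\to\PP^1$
which is an orientation preserving diffeomorphism from $\Delta$ to $\C$ and
sends $\Sigma:=C-\Delta$ to $\infty$. The maps $\varphi$ and $q$ are
transverse. Let $Z$ be their fibre product, with projections $p:Z\to C$ and
$\Phi:Z\to E$. The section $C$ and the surface $R$ are the inverse images of
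$C_E$ and $R_E$. For an area form $\nu$ on $C$ of total area $A/2$, set
$$\theta=\Phi^*\theta_E+p^*\nu .$$
Over $\Delta$, the map $\Phi$ identifies $\theta$ with a K\"ahler form on
$E-F_\infty$. Over $\Sigma$, the form $\theta$ is the sum of area forms on
$\Sigma\times F_\infty$. Hence $\theta$ is symplectic, and so are $C$ and $R$.
Its class is $(2g-2+e)F+\tau C$, and this gives i). To obtain iv), take for $T$
the complement in $F_\infty$ of an open disc containing the three points of
$(C_E\cup R_E)\cap F_\infty$.

Outside the finitely many critical points of $p$, the tangent bundle of $Z$ is
the symplectic direct sum of $p^*TC$ and of the pull back of the vertical
tangent bundle of $E$. The latter has first Chern class $-K_E-2F=-eF$. Thus
$K(\theta)=(2g-2+e)F$. The cuspidal fibres give $\chi(Z)=12e$, and
$K(\theta)^2=0$ gives the signature. This proves ii).

The part of $Z-C$ over $\Delta$ is the Milnor fibre of a Brieskorn
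singularity, so it is simply connected (\cite{mil}). Over the complement of a
slightly smaller disc, $Z-C$ is a trivial bundle of punctured tori. Van
Kampen's theorem gives iii).

For v), choose disjoint discs $D_1,\dots,D_e$ in the $t$-plane, each containing
six roots of $t^{6e}-1$. Near $\partial D_l$ this polynomial has a sixth root
$\rho$, and $(x,y)=(\rho^2x_0,\rho^3y_0)$ trivializes the family of affine
curves. For $l<e$, two simple closed curves generating the homology of the
fibre then give two disjoint tori of square zero, lying over parallel copies of
$\partial D_l$. Join a root in $D_l$ to a root in $D_e$ by an arc which crosses
$\partial D_l$ once and avoids the other discs and roots. Along this arc the
same formula transports each of the two curves, and shrinks it to a point at
both ends. The two cycles thus obtained pair with the two tori over
$\partial D_l$ according to the intersection form of the fibre, and miss the
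other tori.
\end{proof}

We now define the surgery. Let $L_1,\dots,L_r\subset Y$ be disjoint connected
oriented surfaces, of genera $g_i\geq1$ and squares $e_i>0$. Let $\alpha_i$ be
a positive area form on $L_i$, of total area
\begin{equation}\label{area}
A_i<2g_i-2+e_i .
\end{equation}
Let $(Z_i,\theta_i,C_i)$ be given by Lemma \ref{model} for $(g_i,e_i,A_i)$. By
Moser's theorem there is an area preserving diffeomorphism $f_i:L_i\to C_i$. Fix
one, together with $\psi_i$ as in Theorem \ref{sum}, and let $X$ be the smooth
sum of $Y$ with all the $Z_i$. The tubular neighbourhoods are taken so small
that $Z_i^\circ$ contains the objects listed in iv) and v), and that $Y^\circ$
contains any compact subset of $Y-\bigcup L_i$ assigned in advance.

\begin{prop}\label{surgery}
a) There is a map $\pi:X\to Y$ of degree one, equal to the identity on
$Y^\circ$, which induces an isomorphism of fundamental groups. In $H^2(X,\R)$
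we have $R_i=2\pi^*L_i$, and
$$b^+(X)=b^+(Y)+\sum_i(2e_i+2g_i-2),\qquad
b_2(X)=b_2(Y)+\sum_i(12e_i+4g_i-4).$$

b) Let $\omega$ be a symplectic form on $Y$ such that
$\omega|_{L_i}=\epsilon_i\alpha_i$ with $\epsilon_i=\pm1$, and such that
$[\omega]-K(\omega)$ is a real linear combination of the $L_i$. Then $X$ has a
canonical form $\Omega$, equal to $\omega$ on $Y^\circ$ and to
$\epsilon_i\theta_i$ on $Z_i^\circ$, of class
$\pi^*(K(\omega)+2\sum_i\epsilon_iL_i)$.
\end{prop}

\begin{proof}
a) Let $N_i$ be the closed tubular neighbourhood of $L_i$, and let
$\hat Z_i\subset X$ be the union of $Z_i^\circ$ and its collar. Near $C_i$, the
map $p_i$ is homotopic to the projection of the normal bundle. Hence the
identification $\partial\hat Z_i=\partial N_i$ extends to a map
$\hat Z_i\to N_i$ homotopic to $f_i^{-1}\circ p_i$. This defines $\pi$, which
has degree one. It induces an isomorphism on $\pi_1$ by iii) and van Kampen's
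theorem. The Betti numbers follow from ii) and the additivity of $\chi$ and
$\sigma$.

Since $e_i\neq0$, the group $H^1(\partial N_i,\R)$ is pulled back from the
base, so $H^1(\hat Z_i,\R)$ surjects onto it. By the Mayer--Vietoris sequence,
the restriction
\begin{equation}\label{inj}
H^2(X,\R)\longrightarrow H^2(Y^\circ,\R)\oplus\bigoplus_iH^2(Z_i^\circ,\R)
\end{equation}
is injective. Both $R_i$ and $2\pi^*L_i$ restrict to $2e_iF$ on $Z_i^\circ$,
and to zero on the other pieces. They are therefore equal.

b) The map $f_i$ is a symplectomorphism from $(L_i,\omega)$ to
$(C_i,\epsilon_i\theta_i)$. If $\epsilon_i=-1$, the symplectic orientations of
both normal bundles are opposite to the original ones, so $\psi_i$ still
reverses orientation. Theorem \ref{sum} gives a symplectic form $\Omega$ on the
same manifold $X$, with the stated restrictions.

Consider the three classes
$$[\Omega],\qquad K(\Omega),\qquad
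\pi^*\Big(K(\omega)+2\sum_i\epsilon_iL_i\Big).$$
On $Y^\circ$ they all restrict to $K(\omega)$. On $Z_i^\circ$ the first two
restrict to $\epsilon_i(2g_i-2+e_i)F$, by ii). The third restricts to
$(K(\omega)\cdot L_i+2\epsilon_ie_i)F$. This is the same class, because
adjunction gives $K(\omega)\cdot\epsilon_iL_i=2g_i-2-e_i$. By (\ref{inj}) the
three classes coincide.
\end{proof}

\begin{proof}{\bf (of Theorem \ref{signs})}
Since $L_i$ is Lagrangian, $e_i=2g_i-2>0$. A Thom form of $L_i$ has integral
$e_i$ on $L_i$. Adding an exact form, we obtain a closed form $\eta_i$, dual to
$L_i$ and supported near it, whose restriction to $L_i$ is a positive area
form. For small $\delta>0$ all the forms
$$\omega_\epsilon=\omega+\delta\sum_i\epsilon_i\eta_i$$
are symplectic, with canonical class $K(\omega)$. Put
$\alpha_i=\delta\eta_i|_{L_i}$. Condition (\ref{area}) reads $\delta<2$, and
Proposition \ref{surgery} applies to every $\omega_\epsilon$.
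\end{proof}

It remains to find suitable Lagrangian surfaces. In a block $\Sigma\times T$ of
genus $g$ we fix standard systems of curves $a_1,b_1,\dots,a_g,b_g$ on $\Sigma$
and $u,v$ on $T$, with $a_j\cdot b_j=u\cdot v=1$. Products of simple closed
curves are Lagrangian tori, and
\begin{equation}\label{int}
(\alpha\times\alpha')\cdot(\beta\times\beta')
=-(\alpha\cdot\beta)(\alpha'\cdot\beta').
\end{equation}
In particular the intersection form of the block is unimodular.

\begin{lem}\label{lagr}
Let $n\geq1$, and let $J_1,\dots,J_r$ be nonempty subsets of $\{r+1,\dots,g\}$.
The block contains disjoint connected oriented Lagrangian surfaces
$L_1,\dots,L_r$, of genus $n^2+1$ and square $2n^2$, with classes
$$L_i=n\,(a_i\times u-b_i\times v)+\sum_{j\in J_i}a_j\times u .$$
Their complement contains embedded tori in the classes $a_j\times v$ and
$b_j\times u$ for all $j$, and in the classes $a_j\times u$ for $j>r$.
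\end{lem}

\begin{proof}
Let $a_i'$ be a band sum of the left push-offs of $a_i$ and of the $a_j$,
$j\in J_i$, along arcs which miss all the standard curves. It is a simple
closed curve of class $a_i+\sum_{j\in J_i}a_j$. It misses all the $a_j$, and
among $b_1,\dots,b_r$ it meets only $b_i$, transversally in one point.

For each $i$ take one torus $a_i'\times u$, then $n-1$ tori $a_i\times u$, and
finally $n$ tori $b_i\times v$ with the reversed orientation. For each of these
$2nr$ tori use a different parallel copy of $u$ or $v$. Two of the tori meet
only if they have the same index $i$ and involve $u$ and $v$ respectively. In
that case they meet transversally in one point, which is positive by
(\ref{int}). So we have $r$ disjoint connected configurations, each with $n^2$
positive double points.

We remove the double points by Lagrangian surgery (\cite{pol}), which respects
the orientations for the following reason. In suitable local coordinates the
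form is $\operatorname{Re}(dz\wedge dw)$ and the branches are the two axes. By
positivity, they both have the complex orientation, or both the opposite one.
For small real $s>0$, the Lagrangian neck $zw=s$ is the graph of
$d(s\log|z|)$ over the $z$-axis, and symmetrically over the $w$-axis. Cutting
off these functions joins it to the two axes. We obtain the surfaces $L_i$,
with $\chi(L_i)=-2n^2$, in arbitrarily small neighbourhoods of the
configurations.

For the last assertion use close push-offs of $a_j$ and $b_j$, and further
parallel copies of $u$ and $v$.
\end{proof}

\begin{proof}{\bf (of Theorem \ref{group})}
After a small perturbation and a rescaling, the given form $\omega_0$ on $M$
represents an integral class $h_0$. Put $K=K(\omega_0)$, and let $\kappa$ be a
closed form representing $K$. For large $l$ the form
$\omega_1=nl\,\omega_0+\frac{n-1}{2}\kappa$ is symplectic, with canonical class
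$K$. It represents the integral class $h=nl\,h_0+\frac{n-1}{2}K$, and $K+2h$ is
divisible by $n$.

Fix an almost complex structure compatible with $\omega_1$. By Donaldson's
theorem (\cite{d1}), for all large $k$ the class $kh$ is represented by a
connected surface $D$ whose tangent planes are complex up to an angle
$O(k^{-1/2})$. So for large $k$ the form $\omega=k\omega_1+\kappa$ is
symplectic, has canonical class $K$, and is positive on $D$. We choose such a
$k$ with $k\equiv1$ modulo $n$, and so large that $D$ has genus $g\geq n+1$.

We have $[\omega]=K+D$ and $D^2>0$, and the area of $D$ is $2g-2$. Thus
Proposition \ref{surgery} applies to $(M,\omega,D)$. It yields a manifold $Y$
with a canonical form, containing a block of genus $g$. Its canonical class
$K_Y$ is the pull back of $K+2kh$, so all its values on $H_2(Y,\Z)$ are
divisible by $n$.

Apply Lemma \ref{lagr} with $r=n$ and $J_i=\{n+1\}$ for all $i$, and then
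Theorem \ref{signs}. The composite map $X\to Y\to M$ has degree one and induces
an isomorphism of fundamental groups. A map of degree one is surjective on
$H_2$, so $K(\Omega_\epsilon)$ has the same group of values as
$K_Y+2\sum\epsilon_iL_i$. Modulo $n$, this class takes the same values as
$$2\Big(\sum_i\epsilon_i\Big)\,a_{n+1}\times u ,$$
and $a_{n+1}\times u$ takes the value $-1$ on $b_{n+1}\times v$. Since $n$ is
odd, we get $\gcd(n,\dv(\Omega_\epsilon))=\gcd(n,\sum\epsilon_i)$. Every
positive divisor $m$ of $n$ is odd, hence is a sum of $n$ signs.
\end{proof}

\begin{proof}{\bf (of Theorem \ref{main})}
Let $d$ be the least integer $\geq3$, not divisible by $3$, such that
$g_0:=(d-1)(d-2)/2\geq3k+2$. Put $e_0=d^2$. Apply Proposition \ref{surgery} to
a smooth curve of degree $d$ in $\PP^2$, with a small multiple of the
Fubini--Study form. We obtain a simply connected manifold $Y$ with a canonical
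form, whose class $K_Y$ is $2d-3$ times the pull back of a line. We denote by
$Z_0$ the piece just glued in. It contains a surface $R_0$, whose class is a
positive multiple of $K_Y$, and a block $B$ of genus $g_0$.

Apply Lemma \ref{lagr} in $B$, with $n=3$, $r=2k+1$ and
$$J_{2j-1}=\{r+j\}\quad(1\leq j\leq k+1),\qquad
J_{2j}=\{r+j,\,r+j+1\}\quad(1\leq j\leq k).$$
The surfaces $L_i$ have $g_i=10$ and $e_i=18$. Let $\pi:X\to Y$ be given by
Theorem \ref{signs}. We perform the surgeries so close to the $L_i$ that they
affect neither the complement of $B$ nor the tori in the last assertion of
Lemma \ref{lagr}. The manifold $X$ is simply connected, and
$$b^+(X)=1+\sum_{i=0}^r(2e_i+2g_i-2),\qquad b_2(X)=12d^2+4g_0-3+252\,r .$$
Since $d^2=O(k)$, we have $b_2(X)\leq ck$ for a constant $c$.

Set $\Lambda_0=\pi^*K_Y$, and $\Lambda_i=2\pi^*L_i$ for $i\geq1$. These classes
are mutually orthogonal, with $\Lambda_0^2=(2d-3)^2$ and $\Lambda_i^2=72$. The
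classes of the canonical forms $\pm\Omega_\epsilon$ make up the set
$$Q=\Big\{\sum_{i=0}^r\epsilon_i\Lambda_i\ :\ \epsilon_i=\pm1\Big\}.$$
We first show that $Q$ is a differentiable invariant.

\medskip
{\bf Step I.} {\em There is a positive semidefinite subspace
$W\subset H^2(X,\R)$, of dimension $b^+(X)-r-1$, which is orthogonal to all
basic classes.}

Let $W$ be spanned by the following classes:
\begin{itemize}
\item for $0\leq i\leq r$, the $2e_i-2$ tori in $Z_i$ given by Lemma
\ref{model}, v);
\item for $1\leq i\leq r$, the $2g_i$ tori $a_j\times u$, $a_j\times v$ in the
block of $Z_i$;
\item the $2g_0-r$ classes $a_j\times v+b_j\times u$ ($1\leq j\leq g_0$) and
$a_j\times u$ ($r<j\leq g_0$), formed with the tori of Lemma \ref{lagr} in
$B-\bigcup L_i$.
\end{itemize}
By (A), all basic classes vanish on them. By (\ref{int}) they are mutually
orthogonal, of square $0$ or $2$. They are also linearly independent. Indeed,
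given a linear relation, we pair it with the cycles of Lemma \ref{model}, v),
and with the tori $b_j\times u$, $b_j\times v$ in the blocks of
$Z_1,\dots,Z_r$. This shows that only classes of the third kind occur in it.
But these have independent images in $H_2(Y,\R)$, since the intersection form
of $B$ is unimodular. The total number of classes is $b^+(X)-r-1$, as required.

\medskip
{\bf Step II.} {\em The canonical class $K'$ of any symplectic form on $X$
belongs to $Q$.}

Write $K'=\sum x_i\Lambda_i+w$, with $w$ orthogonal to all the $\Lambda_i$. By
(T), the class $K'$ and the elements of $Q$ are basic. Hence the $\Lambda_i$
and $w$ are orthogonal to $W$. If $w^2>0$, these classes span together with $W$
a positive semidefinite subspace of dimension $b^+(X)+1$, which is impossible.
So $w^2\leq0$.

For $0\leq i\leq r$, the class of $R_i$ is a positive multiple of $\Lambda_i$.
The surface $R_i$ is symplectic for the form $\Omega_{(1,\dots,1)}$, whose
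canonical class is $\sum_l\Lambda_l$. From (A) and the adjunction formula we
get $|K'\cdot R_i|\leq\Lambda_i\cdot R_i$, that is, $|x_i|\leq1$. On the other
hand all canonical classes have the same square, so
$$\sum_i\Lambda_i^2=\sum_ix_i^2\Lambda_i^2+w^2 .$$
It follows that $x_i=\pm1$ for all $i$. Then $K=\sum x_i\Lambda_i$ is the class
of a canonical form, and $K'\cdot K=K^2$. By (T), $K'=K$.

\medskip
{\bf Proof of a).} For $S\subset\{1,\dots,k\}$ let $\epsilon(S)$ be the sign
vector whose entries equal $-1$ exactly at the indices $2j$, $j\in S$. Assume
that $\Omega_{\epsilon(S)}$ is equivalent to $\pm\Omega_{\epsilon(S')}$, and
write $\epsilon=\epsilon(S)$, $\epsilon'=\epsilon(S')$. By Step II there is an
isometry $\gamma$ of $H^2(X,\Z)$ which preserves $Q$ and takes
$K(\Omega_\epsilon)$ to $K(\Omega_{\epsilon'})$.

The set $Q$ is the vertex set of a rectangular box. So $\gamma$ permutes the
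centres $\pm\Lambda_i$ of its facets, and it preserves $\pm\Lambda_0$, the only
ones of odd square. Hence there is a permutation $s$ of $\{1,\dots,r\}$ with
$$\gamma(\epsilon_i\Lambda_i)=\epsilon'_{s(i)}\Lambda_{s(i)} .$$

Now reduce modulo $3$. The map $\pi^*$ remains injective, since $\pi$ has
degree one, and the classes $a_j\times u$ remain independent in $Y$. By Lemma
\ref{lagr}, the linear relations among $\Lambda_1,\dots,\Lambda_r$ modulo $3$
are therefore generated by
$$\Lambda_{2j-1}-\Lambda_{2j}+\Lambda_{2j+1}\equiv0,\qquad 1\leq j\leq k .$$
If $2j$ and $2j'$ are the smallest and the largest even index in a nontrivial
relation, then $2j-1$ and $2j'+1$ also occur in it. So the supports of the
relations with three terms are exactly the triples $T_j=\{2j-1,2j,2j+1\}$, and
$s$ permutes these triples. Two distinct triples meet only when they are
consecutive. Thus $s$ acts on the indices $j$ as the identity, or as
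$j\mapsto k+1-j$.

Finally, $\sum_{i\in T_j}\epsilon_i\Lambda_i\equiv0$ if and only if $j\in S$,
and likewise for $\epsilon'$ and $S'$. We conclude that $S'$ equals $S$ or its
mirror image. This leaves at least $2^{k-1}$ forms as in a).

\medskip
{\bf Proof of b).} Each element of $Q$ takes the value $\pm6$ on a homology
class mapping to $a_1\times u\in H_2(Y,\Z)$. Its square $(2d-3)^2+72r$ is prime
to $6$. So the elements of $Q$ are primitive characteristic vectors with the
same square. Since $b^\pm(X)\geq2$, Wall's theorem (\cite{wall}) shows that any
two of them are related by an isometry of $H^2(X,\Z)$. By Freedman's theorem
(\cite{free}) this isometry is induced by an orientation preserving
homeomorphism (the same argument is used in \cite{cat2}, Proposition 2.1).
\end{proof}

\begin{proof}{\bf (of Theorem \ref{growth})}
The upper bound is Proposition \ref{upper}. For the lower bound take
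$k=\lfloor b/c\rfloor$ in the preceding proof, which shows that the $2^{k-1}$
classes lie in distinct orbits.
\end{proof}

\section{Application to fundamental groups and to pluricanonical pencils.}

\begin{cor}
For every finitely presented group $G$ and every $N$ there is a 4-manifold with
fundamental group $G$ carrying $N$ pairwise inequivalent canonical symplectic
forms.
\end{cor}

\begin{proof}
By \cite{gom}, the group $G$ is the fundamental group of a symplectic
4-manifold $M$. Apply Theorem \ref{group} with $n=3^{N-1}$.
\end{proof}

A canonical form can also be studied through the monodromy of its
pluricanonical Lefschetz pencils. Theorem \ref{main} shows that the smooth
manifold does not determine these pencils either.

\begin{cor}
Let $X$ be as in Theorem \ref{main}. For all large $m$, the manifold $X$
carries $2^{k-1}$ Lefschetz pencils which are $m$-canonical for suitable
canonical forms, and which have the same genus and the same numbers of base
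points and of critical points. Their fibre classes are related by
homeomorphisms of $X$, but no two of the pencils are isomorphic.
\end{cor}

\begin{proof}
By \cite{d2}, for large $m$ each of the forms, of class $K$, admits a Lefschetz
pencil with symplectic fibres of class $mK$. There are $m^2K^2$ base points,
and the genus $g$ satisfies $2g-2=m(m+1)K^2$. These numbers depend only on
$K^2=2\chi+3\sigma$, and together with $\chi(X)$ they determine the number of
critical points. The homeomorphisms are those of part b). An isomorphism of two
pencils would carry one class $K$ to plus or minus another, and this was
excluded in the proof of part a).
\end{proof}

\begin{thebibliography}{99}

\bibitem{aak} A. Akhmedov, D. Auroux, L. Katzarkov, {\em Canonical symplectic
forms on Horikawa surfaces}, arXiv:2612.00600.

\bibitem{cat1} F. Catanese, {\em Connected components of moduli spaces},
J. Differential Geom. 24 (1986), 395--399.

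\bibitem{cat2} F. Catanese, {\em Symplectic structures of algebraic surfaces
and deformation}, arXiv preprint, 2002.

\bibitem{dgs} P. Delsarte, J. M. Goethals, J. J. Seidel, {\em Spherical codes
and designs}, Geom. Dedicata 6 (1977), 363--388.

\bibitem{d1} S. K. Donaldson, {\em Symplectic submanifolds and almost-complex
geometry}, J. Differential Geom. 44 (1996), 666--705.

\bibitem{d2} S. K. Donaldson, {\em Lefschetz pencils on symplectic manifolds},
J. Differential Geom. 53 (1999), 205--236.

\bibitem{fs} R. Fintushel, R. Stern, {\em The canonical class of a symplectic
4-manifold}, Turkish J. Math. 25 (2001), 137--145.

\bibitem{free} M. Freedman, {\em The topology of four-dimensional manifolds},
J. Differential Geom. 17 (1982), 357--453.

\bibitem{gom} R. Gompf, {\em A new construction of symplectic manifolds},
Ann. of Math. 142 (1995), 527--595.

\bibitem{ham} M. J. D. Hamilton, {\em On the geography of symplectic
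4-manifolds with divisible canonical class}, arXiv:0901.2734.

\bibitem{iida} N. Iida, {\em Stein structures not determined by the contact
boundary}, arXiv:2608.09361.

\bibitem{km} P. Kronheimer, T. Mrowka, {\em The genus of embedded surfaces in
the projective plane}, Math. Res. Lett. 1 (1994), 797--808.

\bibitem{leb} C. LeBrun, {\em Diffeomorphisms, symplectic forms and Kodaira
fibrations}, Geom. Topol. 4 (2000), 451--456.

\bibitem{mt} C. McMullen, C. Taubes, {\em 4-manifolds with inequivalent
symplectic forms and 3-manifolds with inequivalent fibrations},
Math. Res. Lett. 6 (1999), 681--696.

\bibitem{mil} J. Milnor, {\em Singular points of complex hypersurfaces},
Ann. of Math. Studies 61, Princeton, 1968.

\bibitem{mst} J. Morgan, Z. Szab\'o, C. Taubes, {\em A product formula for the
Seiberg--Witten invariants and the generalized Thom conjecture},
J. Differential Geom. 44 (1996), 706--788.

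\bibitem{pol} L. Polterovich, {\em The surgery of Lagrange submanifolds},
Geom. Funct. Anal. 1 (1991), 198--210.

\bibitem{ruan} Y. Ruan, {\em Symplectic topology on algebraic 3-folds},
J. Differential Geom. 39 (1994), 215--227.

\bibitem{sal} D. Salamon, {\em Uniqueness of symplectic structures},
Acta Math. Vietnam. 38 (2013), 123--144.

\bibitem{smi} I. Smith, {\em On moduli spaces of symplectic forms},
Math. Res. Lett. 7 (2000), 779--788.

\bibitem{t1} C. Taubes, {\em The Seiberg--Witten invariants and symplectic
forms}, Math. Res. Lett. 1 (1994), 809--822.

\bibitem{t2} C. Taubes, {\em More constraints on symplectic forms from
Seiberg--Witten invariants}, Math. Res. Lett. 2 (1995), 9--13.

\bibitem{vid} S. Vidussi, {\em Homotopy K3's with several symplectic
structures}, Geom. Topol. 5 (2001), 267--285.

\bibitem{wall} C. T. C. Wall, {\em On the orthogonal groups of unimodular
quadratic forms}, Math. Ann. 147 (1962), 328--338.

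\bibitem{wit} E. Witten, {\em Monopoles and four-manifolds},
Math. Res. Lett. 1 (1994), 769--796.

\end{thebibliography}

\end{document}
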